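\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{note}[thm]{Note}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\ol}{\overline}
\newcommand{\p}{\partial}
\renewcommand{\tilde}{\widetilde}
\DeclareMathOperator{\inte}{int}

\title{Smooth surfaces which are rigid in the small}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a $\C^\infty$ surface in Euclidean 3-space with a point which has arbitrarily small rigid neighborhoods: every smooth, or even $\C^8$, isometric immersion of one of these neighborhoods is the restriction of a rigid motion. Thus smooth surfaces need not be locally bendable. Rigidity originates in small islands of negative curvature, and spreads to the rest of the surface by unique continuation for the Darboux equation, following a method of Ghomi and Spruck.
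\end{abstract}

\maketitle

\section{Introduction}

In classical surface theory rigidity is a global phenomenon. Closed convex surfaces are determined by their metrics, whereas a sufficiently small piece of a surface is expected to bend. Whether this can always be done is the problem of bending \emph{in the small} \cite{efimov,sabitov:survey,spivak}. We show that for smooth surfaces the answer is no. Indeed the germ of a smooth metric may have exactly one realization in space.

\begin{thm}[Main Theorem, First Version]\label{thm:main}
There exists a smooth embedding $f$ of the square $M:=(-1,1)^2$ into $\R^3$ which is rigid on $M$, and on a sequence of concentric open squares $U_j$ shrinking to the origin $o$. In particular, every smooth immersion of a neighborhood of $o$ which is isometric to $f$ is congruent to $f$ near $o$.
\end{thm}

In Section \ref{sec:finite} we extend this result to competing immersions of class $\C^8$. \emph{Smooth} means $\C^\infty$, and two immersions are \emph{isometric} if they induce the same metric. We call $f$ \emph{rigid on $U$} if every smooth immersion $\tilde f\colon U\to\R^3$ isometric to $f$ has the form $\rho\circ f$ for a \emph{rigid motion} $\rho$, that is, an isometry of $\R^3$ of either orientation. It is not assumed that $\tilde f$ is close to $f$, or is joined to $f$ by a \emph{bending}, i.e., a continuous family of isometric immersions.

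It is classical that a smooth surface bends near any point of nonzero curvature, and an analytic surface bends near any point where its second fundamental form is nonzero; see \cite{sabitov:survey,spivak}. Obstructions at planar points were found by Hopf and Schilt \cite{hopf-schilt}. In the 1940s Efimov \cite{efimov} discovered analytic surfaces, such as the graph of $x^9+\lambda x^7y^2+y^9$ with $\lambda$ transcendental, in which no neighborhood of the origin can be bent through analytic surfaces. His argument concerns Taylor series, and does not exclude smooth bendings. Moreover, no analytic surface satisfies Theorem \ref{thm:main}, since the Cauchy--Kovalevskaya theorem gives every analytic metric many noncongruent local realizations. In the smooth category, Efimov and Usmanov \cite{efimov-usmanov} and Sabitov \cite{sabitov:corrugated} found surfaces of revolution which are \emph{infinitesimally} rigid near a pole.

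To our knowledge, Theorem \ref{thm:main} gives the first surface which is uniquely determined by its metric in the small. The second fundamental form of our example does not even vanish at $o$. So locally smooth surfaces can be more rigid than analytic ones, which is the reverse of what happens for tight surfaces \cite{gqrz}. We build on two earlier works. Ghomi and Spruck \cite{ghomi-spruck} subtracted the Darboux equations of two isometric immersions, and applied unique continuation to the difference, to show that a positively curved surface is rigid once any curve segment in it is held fixed. More recently, a preprint of OpenAI \cite{openai} produced a smooth metric with no smooth local isometric immersion in $\R^3$. There a region of negative curvature, surrounded by positive curvature, is obstructed by means of one-sided estimates, a concentrated perturbation of the metric, and Baire's theorem. Sections \ref{sec:chord} and \ref{sec:contact} adapt that strategy, although they use no result of \cite{openai}.

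The plan of the proof is to make the surface itself supply the fixed curve required in \cite{ghomi-spruck}. We take a graph which is positively curved except at $o$ and on a sequence of small islands converging to $o$ (Section \ref{sec:islands}). Isometric immersions of such an island obey estimates of all orders on both sides of a chord (Section \ref{sec:chord}). We then perturb the surface, rather than its metric, by a small bump on the chord. The surface $f$ accommodates the bump by construction, but in an isometric surface with other asymptotic directions the bump emits a wave which violates the estimates. It follows that, for generic $f$, each competitor is congruent to $f$ on some island (Section \ref{sec:contact}). Unique continuation carries this congruence out of that island, over the positively curved region, and into all other islands (Section \ref{sec:unique}).

\begin{note}[Regularity]
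Some condition on the differentiability of $\tilde f$ is needed, since by the Nash--Kuiper theorem no surface is rigid among $\C^1$ immersions. We do not know whether $\C^8$ can be lowered to $\C^2$.
\end{note}

\section{Beginning of the Proof: Islands}\label{sec:islands}

The \emph{graph} of a smooth function $u$ of $y=(y_1,y_2)$ is the map $f(y):=(y,u(y))$. Let $g$ be its metric, $\nabla$ the connection of $g$, and
$$
K=\frac{\det D^2u}{(1+|Du|^2)^2}
$$
its curvature. The second fundamental form $\II$ of $f$ is a nonzero multiple of $D^2u$. Let $\tilde f$ be isometric to $f$, with unit normal $\tilde\nu$ and second fundamental form $\tilde\II$. For a unit vector $e$, the \emph{height function} $z:=\langle\tilde f,e\rangle$ satisfies $\nabla^2z=\langle\tilde\nu,e\rangle\tilde\II$ and $1-|\nabla z|^2=\langle\tilde\nu,e\rangle^2$. So it solves the Darboux equation
\begin{equation}\label{eq:darboux}
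\det(\nabla_{ij}z)=K\det(g_{ij})\,(1-|\nabla z|^2).
\end{equation}

\subsection{Admissible immersions}
An \emph{island} is a smooth closed disk $D$ such that $K<0$ in $\inte(D)$, while $K=0$ and $dK\neq0$ on $\p D$. A \emph{frame} for $D$ is a system of affine coordinates $(t,x)$, indexed by $1$ and $2$ respectively, such that $\Omega:=\{|t|,|x|\leq1\}$ contains $D$ in its interior and $K>0$ on $\Omega\setminus D$. For $z\in\C^3(\Omega)$ with $\nabla_{22}z\neq0$ set
$$
c:=-\frac{\nabla_{12}z}{\nabla_{22}z},\qquad
k:=\frac{K\det(g_{ij})(1-|\nabla z|^2)}{(\nabla_{22}z)^2},\qquad
X:=\p_t+c\,\p_x.
$$
We say that $z$ is \emph{admissible} provided that
\begin{enumerate}
\item[(i)] $|\nabla z|<1$ and $\nabla_{22}z>0$ on $\Omega$,
\item[(ii)] each integral curve of $X$ which meets $D$ joins the sides $t=\pm1$ of $\Omega$ without touching the sides $x=\pm1$,
\item[(iii)] the restriction of $XK$ to $\p D$ has exactly two zeros, called the \emph{tips}, and they are simple,
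\item[(iv)] $\max_\Omega|k_x|<2|k_x(q)|$ for each tip $q$.
\end{enumerate}
These conditions are open in the $\C^3$ topology. The last one is needed only in Section \ref{sec:finite}. An immersion $\tilde f$ isometric to $f$ is \emph{admissible on $D$} if, for some frame, it is defined near $\Omega$ and has an admissible height function.

Let $\C^\infty_D$ be the Fr\'echet space of smooth functions on $\R^2$ supported in $D$. Replacing $u$ by $u+\phi$, for $\C^3$-small $\phi\in\C^\infty_D$, changes $K$ by at most $C\|\phi\|_{\C^3}\operatorname{dist}(\cdot,\p D)$. So there is an open set
$$
\cU:=\{\phi\in\C^\infty_D:\|\phi\|_{\C^3}<\epsilon_0\}
$$
such that $D$ remains an island, with the same frames, for all $\phi\in\cU$. We give $\cU$ the $\C^\infty$ topology, in which it is a Baire space. The following fact is proved in Sections \ref{sec:chord} and \ref{sec:contact}.

\begin{prop}\label{prop:island}
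For a residual set of $\phi\in\cU$, the graph $f$ of $u+\phi$ has the following property. If $\tilde f$ is smooth, isometric to $f$, and admissible on $D$, then $\tilde f=\rho\circ f$ on $D$ for a rigid motion $\rho$.
\end{prop}

\subsection{The surface}
Let $\alpha_0\geq0$ be the smooth function on $(-1,1)$ given by $e^{-1/s^2}\sin^2(\pi/s)$ for $s>0$ and $e^{-1/s^2}$ for $s<0$. It vanishes only at $0$ and at the points $1/j$, $j\geq2$, and $\alpha_0''(1/j)>0$. Set
$$
\ell_j:=\frac{2}{2j+1},\qquad U_j:=(-\ell_j,\ell_j)^2,\qquad j\geq1.
$$
For $j\geq2$ let $0\leq\chi_j\leq1$ be a smooth function with compact support in $(\ell_j,\ell_{j-1})$ which equals $1$ near $1/j$. Let $A_0''=\alpha_0$ with $A_0(0)=A_0'(0)=0$, and $A_j''=\chi_j$ with $A_j=0$ on $[\ell_{j-1},1)$. For constants $0<\delta_j<\ell_j$, to be chosen below, set
$$
u_0:=\frac{y_2^2}{2(1-y_1^2)}+A_0(y_1),\qquad
u:=u_0-\sum_{j\geq2}\delta_j^2A_j(y_1).
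$$
We require that $\|\delta_j^2A_j\|_{\C^j}\leq2^{-j}$, so $u$ is smooth. With $\alpha:=\alpha_0-\sum\delta_j^2\chi_j$ we have
\begin{equation}\label{eq:det}
\det D^2u=\frac{1}{1-y_1^2}\left(\Big(\frac{y_2}{1-y_1^2}\Big)^2+\alpha(y_1)\right).
\end{equation}
Fix closed disks $B_j\subset\{\chi_j(y_1)=1\}$ centered at $p_j:=(1/j,0)$. These converge to $o$. If $\delta_j$ is small, then the set where $\alpha\leq0$ in $(\ell_j,\ell_{j-1})$ is a short interval about $1/j$, on which $\alpha=\alpha_0-\delta_j^2$ and $\alpha''>0$. Thus $K>0$ on $M$, except at $o$ and on a sequence of islands
$$
D_j\subset B_j\cap\{|y_2|\leq\delta_j\}.
$$
Let $\cU_j$ be the set $\cU$ associated with $D_j$, where we take $\epsilon_0\leq\delta_j^3$. Note that $u|_{B_j}$ depends only on $\delta_2,\dots,\delta_j$.

\begin{lem}\label{lem:small}
Fix $j$ and $\delta_2,\dots,\delta_{j-1}$. If $\delta_j$ is sufficiently small, then for all $\phi\in\cU_j$, every immersion $\tilde f\colon B_j\to\R^3$ which is isometric to the graph of $u+\phi$ and has $\|\tilde f\|_{\C^4}\leq j$ is admissible on $D_j$.
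\end{lem}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\delta:=\delta_j\to0$. A subsequence converges in $\C^3$ to an immersion $f_*$ which is isometric to the graph with $\delta=0$ and $\phi=0$. By \eqref{eq:det} the curvature of $f_*$ has a nondegenerate minimum, equal to zero, at $p_j$. So the mean curvature $H$ of $f_*$ satisfies $|H|\geq\sqrt K\geq|y-p_j|/C$ near $p_j$. Since $H$ is $\C^1$, it follows that $H(p_j)\neq0$; otherwise the inequality would fail along the kernel of $dH(p_j)$. Hence the second fundamental form of $f_*$ has rank one at $p_j$.

Choose affine coordinates $(t,x)$ centered at $p_j$ so that $\p_t$ spans the kernel of this form, and the quadratic part of $y_2^2/(1-y_1^2)^2+\alpha_0(y_1)$ is $t^2+x^2$. Let $e$ be the unit normal of $f_*$ at $p_j$ for which $\nabla_{22}\langle f_*,e\rangle>0$. Consider the height functions $\langle\tilde f,e\rangle$ along our subsequence. They eventually satisfy (i) on a fixed neighborhood of $p_j$. Since $\|\phi\|_{\C^3}\leq\delta^3$,
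$$
c(\delta t,\delta x)\to0,\qquad \delta^{-2}k(\delta t,\delta x)\to C(t^2+x^2-1)
$$
in $\C^1$ on compact sets, for some $C>0$. On $\p D_j$ the differential $dK$ is that of the unperturbed graph, whose curvature converges smoothly, after the same rescaling, to a positive multiple of $t^2+x^2-1$. So the rescaled $\p D_j$ converges to the unit circle, and the rescaled $XK$ converges on it, in $\C^1$, to a positive multiple of $t$. Thus (ii) and (iii) eventually hold on the square $|t|,|x|\leq3\delta/2$, and the rescaled tips converge to $(0,\pm1)$. Finally $\max|k_x|/|k_x(q)|\to3/2$ for each tip $q$, which gives (iv). After a dilation of the coordinates, this is a contradiction.
\end{proof}

Choose $\delta_2,\delta_3,\dots$ successively by Lemma \ref{lem:small}. Then choose $\phi_j\in\cU_j$ by Proposition \ref{prop:island}, with $\|\phi_j\|_{\C^j}\leq2^{-j}$. The surface of Theorem \ref{thm:main} is
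\begin{equation}\label{eq:f}
f:=\text{the graph of }\ u+\sum_{j\geq2}\phi_j.
\end{equation}

\section{Estimates Away from a Chord}\label{sec:chord}

Fix an island $D$ and a frame. Let $z\in\C^7(\Omega)$ be an admissible solution of \eqref{eq:darboux} for the graph of $u+\phi$, where $\phi\in\cU$. Extend $c$ to a compactly supported function on $\R^2$ by a fixed linear extension operator, and define $\sigma$ by
$$
X\sigma=0,\qquad\sigma(0,x)=x.
$$
Then $\sigma_x>0$, and $\sigma\in\C^2(\Omega)$ depends continuously on $(\phi,z)\in\C^7\times\C^7$. The level sets of $\sigma$ will be called \emph{chords}. The tips are the critical points of $\sigma|_{\p D}$. So they are the points $q^-$ and $q^+$ where $\sigma|_D$ attains its minimum and maximum. At $q^-$ the differential $dK$ is a negative multiple of $d\sigma$. Since $k$ is a positive multiple of $K$, we obtain
\begin{equation}\label{eq:tip}
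k_x(q^-)<0.
\end{equation}
Our aim in this section is the following variant of the cap estimate in \cite{openai}. Here the chord may pass through any interior point of the island.

\begin{lem}\label{lem:chord}
Let $p\in\inte(D)$. Suppose that $\phi_n\in\cU$ converge to $\phi$ in $\C^8$, and are bounded in every $\C^s$ on compact subsets of $\Omega\setminus\{p\}$. Let $z_n$ be smooth solutions of \eqref{eq:darboux} on $\Omega$, for the graphs of $u+\phi_n$, which are bounded in $\C^8$ and converge to $z$ in $\C^7$. Then $z_n$ are bounded in every $\C^s$ on compact subsets of $D\setminus\{\sigma=\sigma(p)\}$.
\end{lem}

\subsection{The differentiated equation}
By (i) we may write \eqref{eq:darboux} as
\begin{equation}\label{eq:G}
z_{tt}=G(t,x,z_t,z_x,z_{tx},z_{xx}),
\end{equation}
where $G$ is smooth and is determined by the metric. First we find the linearization of \eqref{eq:G}; compare \cite[Lem. 2.1]{han-khuri}. Put $\omega:=\sqrt{\det(g_{ij})}$, $a:=\nabla_{22}z/\omega$, and
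$$
F(z):=\det(\nabla_{ij}z)/\omega-K\omega(1-|\nabla z|^2)=a\,(z_{tt}-G).
$$
The cofactor matrix of $(\nabla_{ij}z)$, divided by $\omega^2$, represents the tensor $(\Delta z)g-\nabla^2z$ with raised indices. By the Ricci identity the divergence of this tensor is $-K\,dz$. At a solution, the quadratic form of the cofactor matrix is $\nabla_{22}z\,\big((\xi_1+c\xi_2)^2+k\xi_2^2\big)$. Consequently
$$
F'(z)v=(X+c_x)(aXv)+(akv_x)_x+3K\omega\langle\nabla z,\nabla v\rangle,
$$
and the linearization of \eqref{eq:G} is $F'(z)/a$.

Now let $z$ be smooth and $s\geq8$. Differentiate \eqref{eq:G} $s$ times in $x$, and set $v:=\p_x^sz$. Besides the linearization applied to $v$, the only terms with derivatives of $z$ of order greater than $s$ are
$$
s\big(2c_xv_t+(c^2+k)_xv_x\big)=s\big(2c_xXv+k_xv_x\big).
$$
Thus $P(\p_x^sz)=R$, where
\begin{equation}\label{eq:P}
Pv:=(X+c_x)Xv+(kv_x)_x+\beta Xv+\gamma v_x,\qquad \gamma=sk_x\ \text{ on }\p D.
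\end{equation}
The coefficients $\beta$, $\gamma$ involve at most three derivatives of $z$, so $P$ is defined for $\C^7$ solutions as well. The remainder $R$ is a sum of products of derivatives of $G$ with derivatives of $z$ of order at most $s$. A factor of order at least $s-1$ uses at least $s-3$ of the $s$ differentiations, so no product has two such factors. Since $H^s\subset\C^{s-2}$ in the plane, local $H^s$ bounds for $z$ and local bounds for the derivatives of the metric yield local $L^2$ bounds for $R$.

\subsection{The energy inequality}
For $\sigma(q^-)<b<\sigma(q^+)$ let $\Omega_b:=\Omega\cap\{\sigma<b\}$. By (ii) this is the part of $\Omega$ below a graph over the $t$-axis. For $\lambda>0$ set
$$
W:=e^{-\lambda/(b-\sigma)},\qquad \|v\|_W^2:=\int_{\Omega_b}Wv^2,\qquad\|v\|^2:=\int_{\Omega_b}v^2,
$$
where the integrals are with respect to $dt\,dx$.

\begin{lem}\label{lem:energy}
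Fix $s$, $b$, and $0<\theta<(2s+1)|k_x(q^-)|$. There exists $h\in\C^2(\Omega)$ such that, for every $T>0$, there are constants $\lambda$, $C$ with
$$
\theta\|v_x\|_W^2+T\|Xv\|_W^2\leq2\|v_x+hXv\|_W\|Pv\|_W+C\|v\|\big(\|Pv\|_W+\|Dv\|_W\big)
$$
for all $v\in H^2(\Omega_b)$ which vanish near $\p\Omega$. The same $h$, $\lambda$, $C$ serve for all solutions, each with its own $X$, $\sigma$, and $P$, in a $\C^7\times\C^7$ neighborhood of $(\phi,z)$.
\end{lem}

\begin{proof}
Write $\tau:=Xv$ and $\eta:=v_x$. We have $XW=0$, $W_x<0$, and $X\eta=\tau_x-c_x\eta$, and the formal adjoint of $X$ is $-(X+c_x)$. Since $W$ vanishes to infinite order on $\{\sigma=b\}$, there are no boundary terms when we integrate by parts. For any $h$ we obtain
\begin{align*}
2\int W\eta\,(X+c_x)\tau&=\int W_x\tau^2+2Wc_x\tau\eta,\\
2\int W\eta\,(k\eta)_x&=\int(Wk_x-W_xk)\eta^2,\\
2\int Wh\tau\,(X+c_x)\tau&=\int W(hc_x-Xh)\tau^2,\\
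2\int Wh\tau\,(k\eta)_x&=\int W\big(X(hk)-hkc_x\big)\eta^2-2(Wh)_xk\tau\eta.
\end{align*}
Hence
\begin{multline}\label{eq:first}
-2\int W(\eta+h\tau)Pv\\
=\int|W_x|\big(\tau^2-2hk\tau\eta-k\eta^2\big)-\int W\big(Q_0\eta^2+Q_1\tau\eta+Q_2\tau^2\big),
\end{multline}
where $Q_i$ are continuous and independent of $\lambda$, and $Q_0=k_x+2\gamma+X(hk)-hkc_x$. By \eqref{eq:P},
$$
Q_0=(2s+1)k_x+hXk\qquad\text{on }\p D.
$$
Next let $V:=(1+h^2k)|W_x|+\mu kW$, for a constant $\mu$. Multiplying $Pv$ by $Vv$ gives
\begin{equation}\label{eq:second}
-\int v\big(VPv+(XV-\beta V)\tau+(kV_x-\gamma V)\eta\big)=\int V(\tau^2+k\eta^2).
\end{equation}
Since $|V|+|DV|\leq C\sqrt W$, the sum of the left sides of \eqref{eq:first} and \eqref{eq:second} is at most the right side of the desired inequality. The sum of their right sides is the integral of
\begin{multline}\label{eq:form}
|W_x|\big((1+h^2k)\tau^2+(\tau-hk\eta)^2\big)\\
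+W\big((\mu k^2-Q_0)\eta^2-Q_1\tau\eta+(\mu k-Q_2)\tau^2\big).
\end{multline}

Now take $h:=-\Lambda e^{-\Lambda'k^2}Xk$. Then $-Q_0=-(2s+1)k_x+\Lambda(Xk)^2$ on $\p D$. On the compact set $\p D\cap\ol{\Omega_b}$ the function $Xk$ vanishes only at $q^-$. So by \eqref{eq:tip} we may fix $\Lambda$ so large that $-Q_0>\theta$ on this set. Next fix $\Lambda'$ so large that $1+h^2k>1/2$ on $\Omega$. As $k$ vanishes only on $\p D$, we may then fix $\mu$ so large that $\mu k^2-Q_0>\theta$ on $\ol{\Omega_b}$. Finally,
$$
|W_x|/W=\lambda\sigma_x/(b-\sigma)^2\to\infty
$$
uniformly as $\lambda\to\infty$. So, for large $\lambda$, \eqref{eq:form} is at least $W(\theta\eta^2+T\tau^2)$. These choices rest on strict inequalities over compact sets, which persist for nearby solutions.
\end{proof}

\subsection{Proof of Lemma \ref{lem:chord}}
On $\Omega\setminus D$ the metric does not depend on $n$, and \eqref{eq:darboux} is elliptic. By the interior Schauder estimates, $z_n$ are bounded in every $\C^s$ on compact subsets of $\inte(\Omega)\setminus D$. Fix a smooth function $\chi$, compactly supported in $\inte(\Omega)$, with $\chi=1$ near $D$. We claim that for each $s\geq8$ the functions $\chi z_n$ are bounded in $H^s(\Omega_b)$ for all $b<\sigma(p)$. For $s=8$ this holds by assumption.

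Suppose that it holds for $s$. Let $P_n$, $\sigma_n$ correspond to $z_n$, and put $v_n:=\p_x^s(\chi z_n)$. Then $v_n$ and $P_nv_n$ are bounded in $L^2(\Omega_b)$ for all $b<\sigma(p)$. Indeed, near $D$ this follows from the bound for $R$, since $p\notin\ol{\Omega_b}$, and elsewhere from the elliptic estimates. Since $\sigma_n\to\sigma$ uniformly, Lemma \ref{lem:energy} shows that $Dv_n$ are bounded in $L^2(\Omega_b)$ for all $b<\sigma(p)$. This controls the derivatives of order $s+1$ which involve $t$ at most once. For $i\geq2$, applying $\p_t^{i-2}\p_x^{s+1-i}$ to \eqref{eq:G} expresses $\p_t^i\p_x^{s+1-i}z_n$ as a bounded combination of derivatives of order $s+1$ which involve $t$ fewer times, plus a remainder of the same type as $R$. Induction on $i$ gives the claim for $s+1$.

The Sobolev inequality now proves the lemma where $\sigma<\sigma(p)$. The other side follows by the reflection $x\mapsto-x$.\qed

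\section{Contact on an Island}\label{sec:contact}

Here we prove Proposition \ref{prop:island}. Fix a frame and a point $p\in\inte(D)$. Consider the pairs $(\phi,z)\in\cU\times\C^3(\Omega)$ such that $z$ is admissible for the graph of $u+\phi$, and
\begin{equation}\label{eq:independent}
\nabla^2z(p)\ \text{ and }\ D^2(u+\phi)(p)\ \text{ are linearly independent}.
\end{equation}
These form an open subset of a metrizable space, and thus an increasing union of closed sets $\cF_i$. Let $\cB_i$ be the set of $\phi\in\cU$ for which some smooth immersion of $\Omega$, isometric to the graph of $u+\phi$, has a height function $z$ with $(\phi,z)\in\cF_i$ and $\|z\|_{\C^8}\leq i$.

\begin{lem}\label{lem:dense}
Each $\cB_i$ is nowhere dense in $\cU$.
\end{lem}

Assuming this, discard from $\cU$ the sets $\cB_i$ for all $i$, all frames with rational coefficients, and all rational points $p\in\inte(D)$. A residual set remains. Let $\phi$ belong to it, and $\tilde f$ be as in Proposition \ref{prop:island}. Admissibility survives a small change of frame, so we may assume that the frame is rational. Then \eqref{eq:independent} fails at all rational points of $\inte(D)$. By continuity $\tilde\II$ is proportional to $\II$ throughout $\inte(D)$. These forms have the same nonzero determinant, so $\tilde\II=\pm\II$ with a constant sign. The fundamental theorem of surfaces now gives Proposition \ref{prop:island}. It remains to prove Lemma \ref{lem:dense}.

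\subsection{The bump}
Suppose that $\cB_i$ is dense in an open set $\mathcal{O}\subset\cU$, and let $\phi\in\mathcal{O}$. Choose an even integer $N\geq10$ such that $\mathcal{O}$ contains all elements of $\C_D^\infty$ which are sufficiently $\C^{N-2}$-close to $\phi$. Let $\zeta(y):=Z(|y|^2)$, where $Z\geq0$ is a nonzero smooth function with compact support in $(0,1)$. Then
$$
\int_\R\p_{y_1}^N\zeta(0,y_2)\,dy_2=\frac{N!}{(N/2)!}\int_0^\infty Z^{(N/2)}(s)\,s^{-1/2}\,ds>0,
$$
as we see by integrating by parts $N/2$ times. Since $\zeta$ is radial, and derivatives along a line integrate to zero on that line, it follows that
\begin{equation}\label{eq:zeta}
\int_L\p_w^N\zeta\neq0
\end{equation}
for every line $L$ through the origin and every vector $w$ transversal to $L$. The functions
$$
\zeta_n(y):=n^{3/2-N}\zeta\big(n(y-p)\big)
$$
converge to zero in $\C^{N-2}$. So for large $n$ there are $\phi_n\in\cB_i$ with $\|\phi_n-\phi-\zeta_n\|_{\C^n}\leq1/n$. Let $z_n$ be the corresponding height functions. After passing to a subsequence, $z_n\to z$ in $\C^7$. Since $\cF_i$ is closed, $z$ is admissible and satisfies \eqref{eq:independent}. Further, Lemma \ref{lem:chord} applies. We will show that both null directions of $\nabla^2z(p)$ are null for $D^2(u+\phi)(p)$, which contradicts \eqref{eq:independent}.

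\subsection{Asymptotic directions}
Pass to new affine coordinates, again called $(t,x)$, which are centered at $p$ and have $\p_t=X(p)$. Then $\sigma_t(p)=0$ and $\sigma_x(p)\neq0$. Also $\nabla_{11}z(p)\neq0$, because $\nabla^2z(X,X)=k\nabla_{22}z$ in the old coordinates. So on a fixed neighborhood of $p$ the null directions of $\nabla^2z_n$, which are the asymptotic directions of the corresponding immersion, are spanned by
$$
\xi_\pm=r_\pm\p_t+\p_x,\qquad r_+>r_-.
$$
We suppress the index $n$ in $\xi_\pm$, in $r:=(r_+,r_-)$, and in the metric. The functions $r$ converge in $\C^4$. They satisfy the system of Rozhdestvenskii and Poznyak (see \cite{han-hong}),
\begin{equation}\label{eq:RP}
\xi_\mp r_\pm+\sum_{a,b}\big(\Gamma^1_{ab}-r_\pm\Gamma^2_{ab}\big)\xi_-^a\xi_+^b=\frac{r_\pm-r_\mp}{4}\,\xi_\pm\log|K|.
\end{equation}
To verify it, differentiate $\tilde\II(\xi_+,\xi_+)=0$ along $\xi_-$, and use the equations of Codazzi and Gauss in turn:
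$$
2\,\tilde\II(\nabla_{\xi_-}\xi_+,\xi_+)=-(\nabla_{\xi_+}\tilde\II)(\xi_-,\xi_+)=-\tfrac12\,\tilde\II(\xi_-,\xi_+)\,\xi_+\log|K|.
$$
Since $\tilde\II(\cdot,\xi_+)$ is a nonzero multiple of $dt-r_+dx$, this gives one equation of \eqref{eq:RP}, and the other is symmetric.

Let $C_0$ be a uniform bound for $|r_\pm|$, and for small $d>0$ consider the trapezoid
$$
\Delta:=\{|x|\leq d,\ |t|\leq C_0(2d-x)\}.
$$
Integral curves of $\xi_\pm$, followed downward from any point of $\Delta$, stay in $\Delta$ until they reach its bottom edge. Those through $p$ also reach the top edge. On these two edges $\sigma-\sigma(p)=\pm\sigma_x(p)d+O(d^2)\neq0$. So, by Lemma \ref{lem:chord}, all derivatives of $r$ are bounded there independently of $n$.

\subsection{The wave}
Set $m:=N-3$ and $u_n:=u+\phi_n$. The Christoffel symbols are smooth functions of $Du_n$ and $D^2u_n$, and $\log|K|$ is the sum of $\log|\det D^2u_n|$ and a smooth function of $Du_n$. Derivatives of $u_n$ of order at most $N-2$ are bounded. Those of order $N-1$ are bounded by a multiple of
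$$
E_n(x):=1+n^{1/2}\,\mathbf{1}_{\{|x|\leq C/n\}},
$$
whose integral over $[-d,d]$ is bounded.

Differentiate \eqref{eq:RP} $l$ times in $t$, where $2\leq l\leq m$. Derivatives of $u_n$ of order $N-1$ or $N$ then enter linearly, and those of order $N$ occur only when $l=m$. Thus, if the lower $t$-derivatives of $r$ are bounded on $\Delta$,
\begin{equation}\label{eq:transport}
\big|\xi_\mp(\p_t^lr_\pm)-S_\pm\big|\leq C_1|\p_t^lr|+C_dE_n(x).
\end{equation}
Here $S_\pm=0$ for $l<m$, and for $l=m$
$$
S_\pm:=\frac{r_\pm-r_\mp}{4}\sum_{a,b}u_n^{ab}\,\xi_\pm\big(\p_a\p_b\p_t^m\zeta_n\big),\qquad (u_n^{ab}):=(D^2u_n)^{-1}.
$$
No constant depends on $n$. The constant $C_1$ does not depend on $d$ either, since it involves only $m$, the $\C^1$ bound for $r$, and the bounds for $\Gamma_{ab}^1$, $\Gamma_{ab}^2$, and $d\log|K|$.

Integrate \eqref{eq:transport} along $\xi_\mp$ from the bottom edge, and apply Gronwall's inequality to the maximum of $|\p_t^lr|$ over horizontal slices of $\Delta$. By induction, $\p_t^lr$ is bounded on $\Delta$ for all $l<m$. For $l=m$ we have $|S_\pm|\leq Cn^{3/2}\mathbf{1}_{\{|x|\leq C/n\}}$, and so
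$$
\max_\Delta|\p_t^mr|\leq C_2n^{1/2}+C_d',
$$
with $C_2$ independent of $d$. Now integrate \eqref{eq:transport}, for $\p_t^mr_+$, along the integral curve of $\xi_-$ through $p$, from the bottom edge to the top edge. Since $\p_t^mr_+$ is bounded at \emph{both} ends,
\begin{equation}\label{eq:small}
\limsup_{n\to\infty}\ n^{-1/2}\Big|\int S_+\,dx\Big|\leq2dC_1C_2.
\end{equation}

On the other hand, we can compute this limit. From now on let $r_\pm$, $\xi_\pm$ denote the limiting values at $p$, and put $\mathcal{H}:=D^2(u+\phi)(p)$. After dilation by $n$, our curve converges to the line $t=r_-x$. In the integral of a compactly supported function over this line, $\p_x$ may be replaced by $-r_-\p_t$. Then $\xi_+$ becomes $(r_+-r_-)\p_t$, and $\sum(\mathcal{H}^{-1})^{ab}\p_a\p_b$ becomes $\mathcal{H}(\xi_-,\xi_-)\,\p_t^2/\det\mathcal{H}$. Hence, with $\zeta$ written in the new linear coordinates,
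$$
\lim_{n\to\infty}n^{-1/2}\int S_+\,dx=\frac{(r_+-r_-)^2}{4\det\mathcal{H}}\,\mathcal{H}(\xi_-,\xi_-)\int_\R(\p_t^N\zeta)(r_-x,x)\,dx.
$$
This quantity does not depend on $d$, so it vanishes by \eqref{eq:small}. By \eqref{eq:zeta} we conclude that $\mathcal{H}(\xi_-,\xi_-)=0$. In the same way $\mathcal{H}(\xi_+,\xi_+)=0$. This completes the proof of Lemma \ref{lem:dense}, and of Proposition \ref{prop:island}.

\section{Unique Continuation}\label{sec:unique}

We now spread the congruence from one island to the whole surface. In the positively curved region we use the following case of the theorem of Ghomi and Spruck. The orientation hypothesis of that theorem holds here on an open set, and therefore everywhere by connectedness.

\begin{lem}[Ghomi--Spruck \cite{ghomi-spruck}, Thm. 1.1]\label{lem:GS}
If two positively curved isometric $\C^{2,1}$ immersions of a connected surface into $\R^3$ coincide on a nonempty open set, then they coincide everywhere.
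\end{lem}

To enter and leave the islands we apply their method where the equation is no longer elliptic. One of the cases requires the next result, in which $\{\cdot,\cdot\}$ is the Poisson bracket.

\begin{lem}[H\"ormander \cite{hormander}, Thm. 8.9.1]\label{lem:hormander}
Let $L$ be a linear second order operator, defined near a point $q$, with bounded coefficients and real $\C^1$ principal symbol $\pi$. Let $\psi$ be a smooth function with $\psi(q)=0$ and $\pi(q,d\psi)\neq0$. Suppose that $\{\pi,\{\pi,\psi\}\}>0$ at every nonzero real covector over $q$ where $\pi=\{\pi,\psi\}=0$. Then any $\C^2$ solution of $Lw=0$ which vanishes on $\{\psi>0\}$ vanishes near $q$.
\end{lem}

H\"ormander's pseudoconvexity hypothesis also has a part concerning complex covectors. It is vacuous here, since a real quadratic polynomial has no nonreal double root.

\begin{lem}\label{lem:cross}
Let $f$ be a smooth immersion and $\tilde f$ a $\C^8$ immersion isometric to it. Suppose that, near a point $q$, they coincide on one side of a smooth curve $\Gamma$ through $q$ whose tangent at $q$ is not asymptotic for $f$. Suppose also that either $K(q)<0$, or else $K=0$ and $dK\neq0$ along $\Gamma$. Then $f=\tilde f$ near $q$.
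\end{lem}

\begin{proof}
Let $e$ be any unit vector not tangent to $f$ at $q$, and $z$, $\tilde z$ be the corresponding height functions of $f$, $\tilde f$. It is enough to show that $w:=z-\tilde z$ vanishes near $q$. As in \cite{ghomi-spruck}, subtracting the two copies of \eqref{eq:darboux} gives the linear equation
$$
\sum_{i,j}a^{ij}\nabla_{ij}w+2K\det(g_{ij})\langle\nabla(z+\tilde z),\nabla w\rangle=0,
$$
where $(a^{ij})$ is the cofactor matrix of $(\nabla_{ij}z+\nabla_{ij}\tilde z)$. Take coordinates $(t,x)$ centered at $q$ with $\Gamma=\{t=0\}$ and $w=0$ for $t\leq0$. Since $\Gamma$ is not asymptotic, $a^{11}(q)\neq0$. After a $\C^6$ change of the second coordinate we may assume that $x$ is constant along the vector field $\sum_ja^{1j}\p_j$. The equation then takes the form
$$
w_{tt}+\kappa w_{xx}+b_1w_t+b_2w_x=0,
$$
where $\kappa$ is $\C^5$ and $b_1$, $b_2$ are bounded. For $t\leq0$ the matrix $(a^{ij})$ is a nonzero multiple of the cofactor matrix of $\II$, so $\kappa$ is a positive multiple of $K$ there. Thus either $\kappa(q)<0$, or else $\kappa=t\kappa_1$ with $\kappa_1\in\C^4$ and $\kappa_1(q)\neq0$.

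If $\kappa=t\kappa_1$ with $\kappa_1(q)>0$, let $\pi:=\xi_1^2+\kappa\xi_2^2$ and $\psi:=-t$. The real zeros of $\pi$ over $q$ have $\xi_1=0$, and $\{\pi,\{\pi,\psi\}\}=2\kappa_t\xi_2^2$. So Lemma \ref{lem:hormander} applies.

In the remaining cases, near $q$ and for $t>0$, we have $\kappa\leq-t/C$ and $|\kappa_t|\leq2|\kappa|/t$. Take a small $\epsilon>0$ and a constant $C_0\geq\sup\sqrt{|\kappa|}$, and set
$$
E(t):=\int_{|x|\leq\epsilon-C_0t}\big(w_t^2-\kappa w_x^2\big)\,dx.
$$
By the equation,
$$
(w_t^2-\kappa w_x^2)_t=-2(\kappa w_tw_x)_x-\kappa_tw_x^2+2(\kappa_x-b_2)w_tw_x-2b_1w_t^2.
$$
The choice of $C_0$ makes the boundary terms in $E'$ nonpositive. Hence
$$
E'\leq\big(2/t+C/\sqrt t\,\big)E\leq3E/t
$$
for small $t>0$, and $E/t^3$ is nonincreasing. But $w$ is $\C^3$ and vanishes for $t\leq0$, so $E=O(t^4)$. Therefore $E\equiv0$, and $w$ vanishes near $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
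Let $f$ be given by \eqref{eq:f}, let $U$ be $M$ or one of the squares $U_i$, and let $\tilde f\colon U\to\R^3$ be smooth and isometric to $f$. For large $j$ we have $B_j\subset U$ and $\|\tilde f\|_{\C^4(B_j)}\leq j$. Fix such an index $j_0$. By Lemma \ref{lem:small}, $\tilde f$ is admissible on $D_{j_0}$. By Proposition \ref{prop:island} we may assume, after a rigid motion, that $\tilde f=f$ on $D_{j_0}$.

On the boundary of any island $D_j$ the function $\phi_j$ vanishes to infinite order. So the only asymptotic direction of $f$ there is the kernel of $D^2u$, which is tangent to the level sets of $\p u/\p y_2=y_2/(1-y_1^2)$. By \eqref{eq:det}, it is tangent to $\p D_j$ only where $\alpha'(y_1)=0$. Thus
\begin{equation}\label{eq:nonasymptotic}
\p D_j\ \text{ is not asymptotic at points with }\ y_1\neq1/j.
\end{equation}
By Lemma \ref{lem:cross}, $\tilde f=f$ near such a point of $\p D_{j_0}$, and so on a nonempty open subset of $U^+:=U\cap\{K>0\}$.

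The set $U^+$ is connected. Indeed each island is either contained in $U$ or disjoint from it, and those in $U$ avoid a pair of strips along the top and bottom edges of $U$, because $\delta_j<\ell_j$. By \eqref{eq:det}, any point of $U^+$ is joined to one of these strips by a vertical segment in $U^+$, and the strips are joined through the region $y_1<0$. So Lemma \ref{lem:GS} gives $\tilde f=f$ on $U^+$, and hence on its closure in $U$.

It remains to consider an island $D_j\subset U$. Let $S$ be the closure of the set of points in $D_j$ where $\tilde f\neq f$, and suppose that $S\neq\emptyset$. Then $S$ has interior points, so $|y_1-1/j|$ attains a positive maximum on $S$ at some point $q$. If $q\in\p D_j$, apply Lemma \ref{lem:cross} to $\Gamma=\p D_j$, using \eqref{eq:nonasymptotic}. If $q\in\inte(D_j)$, apply it to the vertical line through $q$. This line is not asymptotic, because $\p_{y_2}^2(u+\phi_j)\geq1-\delta_j^3>0$. In either case $\tilde f=f$ near $q$, which contradicts $q\in S$. So $\tilde f=f$ on $U$.
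\end{proof}

\section{Finite Differentiability}\label{sec:finite}

The proof above uses derivatives of $\tilde f$ of all orders. We now show that on an admissible island they exist automatically, which gives:

\begin{thm}[Main Theorem, Full Version]\label{thm:main2}
Let $f$ be given by \eqref{eq:f}, and $U$ be $M$ or one of the squares $U_j$. Then every $\C^8$ immersion $\tilde f\colon U\to\R^3$ isometric to $f$ has the form $\rho\circ f$ for a rigid motion $\rho$.
\end{thm}

Lemmas \ref{lem:small}, \ref{lem:GS}, and \ref{lem:cross} already apply to $\C^8$ immersions. Smoothness of $\tilde f$ was needed only in Proposition \ref{prop:island}, and only near $\Omega$. If an admissible height function $z$ of $\tilde f$ is smooth there, then so is $\tilde\II=\pm\nabla^2z/\sqrt{1-|\nabla z|^2}$, and hence so is $\tilde f$ by the Gauss--Weingarten equations. Away from $D$ the function $z$ is smooth by elliptic regularity. Thus it suffices to prove:

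\begin{lem}
Every admissible solution $z\in\C^8(\Omega)$ of \eqref{eq:darboux} is smooth near $D$.
\end{lem}

\begin{proof}
We use the notation of Section \ref{sec:chord}. Suppose that $\chi z\in H^s(\Omega_b)$ for all $b<\sigma(q^+)$, as is the case for $s=8$, and put $v:=\p_x^s(\chi z)$. The computation which led to \eqref{eq:P} remains valid for distributions. Indeed, after $s-2$ differentiations of \eqref{eq:G}, derivatives of $z$ of order $s$ or $s-1$ occur with $\C^5$ coefficients, and all factors in the other terms lie in the algebra $H^2$. So $Pv\in L^2(\Omega_b)$.

For $\epsilon>0$ and functions $w$ on $\Omega_b$, extended by zero below $\Omega$, let
$$
Jw(t,x):=\int_0^\infty e^{-r}w(t,x-\epsilon r)\,dr.
$$
Then $J$ inverts $1+\epsilon\p_x$ on distributions which vanish near the bottom edge. It has norm at most $1$ with respect to $\|\cdot\|$, and also with respect to $\|\cdot\|_W$, because $W$ decreases in $x$. So $\epsilon\p_xJ=1-J$ has norm at most $2$. The function
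$$
v^\epsilon:=J^2v=(\p_xJ)^2\p_x^{s-2}(\chi z)
$$
lies in $H^2(\Omega_b)$ and, by (ii), vanishes near $\p\Omega$. With $P':=[\p_x,P]$ and $P'':=[\p_x,P']$, commuting $P$ with $(1+\epsilon\p_x)^2$ gives
$$
Pv^\epsilon=J^2Pv+2\epsilon JP'v^\epsilon-\epsilon^2J^2P''v^\epsilon.
$$
The coefficient of $\p_t^2$ in $P$ is $1$. So, up to first order operators with bounded coefficients, $P'$ equals $\p_x\circ(2c_xX+k_x\p_x)$, and $P''$ is $\p_x$ composed with such an operator. Let $\kappa:=\max_\Omega|k_x|$, $\mathsf{a}:=\|v^\epsilon_x\|_W$, and $\mathsf{b}:=\|Xv^\epsilon\|_W$. It follows that
$$
\|Pv^\epsilon\|_W\leq\|Pv\|_W+(4\kappa+C_0\epsilon)\,\mathsf{a}+C_0\,\mathsf{b}
$$
for $\epsilon\leq1$, where $C_0$ does not depend on $\epsilon$ or $\lambda$. By (iv) and $s\geq8$, we may choose
$$
8\kappa<\theta<(2s+1)|k_x(q^-)|.
$$
Then Lemma \ref{lem:energy} yields
$$
\theta\,\mathsf{a}^2+T\,\mathsf{b}^2\leq2\big(\mathsf{a}+\max|h|\,\mathsf{b}\big)\big((4\kappa+C_0\epsilon)\,\mathsf{a}+C_0\,\mathsf{b}\big)+C(1+\mathsf{a}+\mathsf{b}),
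$$
with $C$ independent of $\epsilon$. Since $h$ and $C_0$ do not depend on $T$, the quadratic terms on the right are absorbed by the left side once $T$ is large and $\epsilon$ is small. So $\mathsf{a}$ and $\mathsf{b}$ stay bounded as $\epsilon\to0$. Hence $Dv\in L^2(\Omega_b)$ for all $b<\sigma(q^+)$.

The other derivatives of order $s+1$ are recovered from \eqref{eq:G}, as in the proof of Lemma \ref{lem:chord}. By induction, $z$ is smooth near $D\setminus\{q^+\}$. By reflection it is smooth near $D\setminus\{q^-\}$ as well.
\end{proof}

\begin{note}[Making a positively curved surface rigid]
Any connected smooth surface of positive curvature, such as a spherical cap, can be made rigid by a smooth modification inside an arbitrarily small disk. To see this, write it locally as the graph of a function $w$ with $w(o)=0$, $Dw(o)=0$, and $D^2w>0$. Choose $\epsilon>0$ so that $w-\epsilon u_0\geq|y|^2/C$ on a small square about $o$. Our construction works equally well when all the graphs are multiplied by $\epsilon$. It yields a function $u_1$ as close to $\epsilon u_0$ as we like, with islands as small as we like. Take a small $a>0$ which is not the value of $w-\epsilon u_0$ at any $p_j$, and replace $w$ on the square by a regularized maximum of $w$ and $u_1+a$. We may assume that the transition zone misses the islands, so both Hessians are positive definite there. The new surface then has $K>0$ on the complement of $o$ and a subfamily of the islands, which includes all but finitely many of them. This complement is connected, and the proof of Theorem \ref{thm:main2} applies.
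\end{note}

\end{document}
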